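# An Exact Brascamp–Lieb Formula and the Transfer of Gaussian Inequalities to Log-Concave Measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Brascamp–Lieb (BL) inequality bounds the variance of a function of a log-concave vector by its gradient and the inverse Hessian of the potential. It says nothing about the sign of a covariance. In this paper, we show that the inequality is the result of applying Jensen's inequality to an identity. Under the original hypotheses of Brascamp and Lieb, every covariance *equals* the expectation of the BL expression, once the two gradients and the Hessian are averaged over one explicit random measure. As a consequence, we determine which convex conditions on a Hessian survive log-concave marginalization: a Prékopa theorem holds if and only if the corresponding minimum principle does. We also find optimal covariance inequalities and optimal couplings under arbitrary convex Hessian constraints. For lattice fields with uniformly convex interactions, the covariance is shown to be the mean Green function of a static random network. A planar sign rule and the exact worst-case decay of correlations follow.

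## 1 Introduction

Many probability models have a density $e^{-U}$ for which little is known beyond the structure of the Hessian $H=\nabla^2U$. This is so for (i) posterior distributions with bounded curvature, (ii) Markov random fields, where $H$ is sparse, (iii) random surfaces and crystals, where $H$ is a weighted Laplacian, and (iv) products of log-concave factors. When $U$ is quadratic, the covariance matrix is $H^{-1}$ and questions about dependence reduce to linear algebra. The central problem is to decide how much of that linear algebra remains valid when $U$ is merely convex.

For a single function, the standard tool is the variance bound of Brascamp and Lieb (1976). It has been extended to pairs of functions (Menz and Otto, 2013; Carlen et al., 2013; Menz, 2014) and continues to be refined (Cordero-Erausquin et al., 2026). Exact formulas are scarcer. Hoeffding's formula covers one dimension, but its direct analogue in higher dimensions holds only for Gaussian measures (Bobkov et al., 2001). The formula of Helffer and Sjöstrand (1994) is general. However, it inverts the sum of $H$ and a differential operator, so facts about inverses of finite matrices do not automatically apply to it.

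The literature on marginals is also relevant. Minimizing over some variables preserves convexity, and Prékopa (1973) proved that integrating $e^{-U}$ over them does too. The pattern has recurred. The minimum principle of Kiselman (1978) received an integral version from Berndtsson (1998), and the minimum principle of Ross and Witt Nyström (2022) received one from the same authors (2024). In each case the preserved condition is stable under adding a positive semidefinite matrix to the Hessian. Conditions without this property, such as the sign conditions of Karlin and Rinott (1980), have needed arguments of their own.

Our method starts from the sum and difference of two independent copies. This device goes back to Ginibre (1970) and Lebowitz (1974), and it was used to identify Gaussian extremizers by Lieb (1990) and Geng and Nair (2014). The closest recent work is that of Nakamura and Tsuji (2025), Milman (2025) and Milman et al. (2026), who derive Gaussian correlation inequalities by iterating it. They follow the *sum* to a central limit and obtain inequalities between integrals. We follow the *difference*, conditionally on the sum, and obtain an identity. As in stochastic localization (Eldan, 2013; Courtade, 2026), this produces a martingale of measures. Here its limit carries the whole covariance.

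Section 2 states the questions and reviews the BL inequality. Section 3 gives the formula and its general consequences, each with a simple example. Section 4 treats lattice fields, and Section 5 concludes. The longer proofs are in the Supplemental Materials (SM).

## 2 Background and Motivation

### 2.1 Hessian Classes

Throughout, $\mu=e^{-U(x)}dx$ is a probability measure on $\mathbb R^p$, with $U\in C^2$ and $H(x)=\nabla^2U(x)$ positive definite for every $x$. We write $\nu(h)=\int h\,d\nu$, entrywise for vectors and matrices.

For a convex set $\mathcal K$ of positive definite matrices, the *Hessian class* $\mathcal P(\mathcal K)$ consists of all such $\mu$ with $H(x)\in\mathcal K$ for every $x$. It contains every Gaussian measure with precision matrix in $\mathcal K$. Eigenvalue bounds, sparsity patterns and sign patterns all define Hessian classes. We ask four questions.

- **Q1.** Is there an exact formula for covariances that inverts only matrices in $\mathcal K$?
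- **Q2.** Which convex conditions on the Hessian survive marginalization? Does every minimum principle have a Prékopa counterpart?
- **Q3.** What are the best covariance bounds and perturbation bounds on $\mathcal P(\mathcal K)$?
- **Q4.** Are the correlations of a convex lattice field those of a static random network?

The literature answers these questions in special cases, and we have not seen them stated in this generality. Theorem 1 answers Q1, and Theorem 2 answers Q2 for potentials that are convex in the integrated variables. Theorems 3 and 4 answer Q3, and Corollary 5 answers Q4.

### 2.2 Lattice Fields

Consider a finite connected graph with a spin $\phi_i\in\mathbb R^m$ at each vertex, and set $\phi_o=0$ at one vertex $o$. Orient the edges, and write $\nabla_e\phi=\phi_i-\phi_j$ for $e=(i,j)$. The *gradient model* has potential

$$
U(\phi)=\sum_e V_e(\nabla_e\phi)+\text{const},\qquad V_e\in C^2,\quad \nabla^2V_e\succeq\alpha I,\quad\alpha>0. \tag{1}
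$$

For positive definite $m\times m$ conductances $C=(C_e)$, define the Laplacian by $\psi^\top L(C)\psi=\sum_e(\nabla_e\psi)^\top C_e\nabla_e\psi$, where $\psi_o=0$. When $V_e(z)=z^\top C_ez/2$, the covariance of $\phi$ is the Green function $L(C)^{-1}$.

For scalar spins and general convex $V_e$, the Helffer–Sjöstrand formula leads to a random walk among conductances that *change with time* (Naddaf and Spencer, 1997; Deuschel et al., 2000). Buchholz et al. (2026) extend that approach to certain non-convex models. A *static* network is available when $e^{-V_e}$ is a mixture of centered Gaussians (Biskup and Spohn, 2011). This excludes such basic potentials as $z^2+z^4$.

### 2.3 Review of the Brascamp–Lieb Inequality

For $f\in C^1$, put $e_f=\nabla f^\top H^{-1}\nabla f$. Let $\mathcal D$ be the vector space of $f\in C^1\cap L^2(\mu)$ with $\mu(e_f)<\infty$. Theorem 4.1 of Brascamp and Lieb (1976) states that

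$$
\operatorname{Var}_\mu(f)\le\mu(e_f),\qquad f\in\mathcal D. \tag{2}
$$

In the other direction, the Cramér–Rao inequality gives

$$
\operatorname{Var}_\mu(f)\ge\mu(\nabla f)^\top\mu(H)^{-1}\mu(\nabla f) \tag{3}
$$

when the integrals exist. Both bounds involve the jointly convex function $(v,A)\mapsto v^\top A^{-1}v$. Its arguments are not averaged at all in (2), and they are averaged over all of $\mu$ in (3).

## 3 The Averaged Hessian Formula

We now construct an intermediate average that gives equality. Set $\Psi_0=U$. For $k=0,1,2,\dots$, let $\nu_k$ be the probability measure proportional to $e^{-\Psi_k}$. Draw two independent points from $\nu_k$, let $M_k$ be their midpoint, and set

$$
\Psi_{k+1}(y)=\Psi_k(M_k+y)+\Psi_k(M_k-y). \tag{4}
$$

Given the whole sequence $(M_k)$, let $\pi$ be the law of

$$
M_0+\varepsilon_1M_1+\varepsilon_2M_2+\cdots, \tag{5}
$$

where the $\varepsilon_k$ are independent fair signs. The symbol $\mathbb E$ denotes expectation over $(M_k)$.

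**Theorem 1.** *Almost surely $\sum_k|M_k|<\infty$, so $\pi$ has compact support. Moreover, $\mathbb E\,\pi(h)=\mu(h)$ for every Borel function $h\ge0$, and for all $f,g\in\mathcal D$,*

$$
\operatorname{Cov}_\mu(f,g)=\mathbb E\left[\pi(\nabla f)^\top\,\pi(H)^{-1}\,\pi(\nabla g)\right]. \tag{6}
$$

The proof is in Section SM1. Jensen's inequality applied to $\pi$ gives (2), and applied to $\mathbb E$ it gives (3).

The same random measure serves for all $f$ and $g$. If $\mu\in\mathcal P(\mathcal K)$, then $\pi(H)\in\mathcal K$ by convexity. In particular, when the coordinate functions lie in $\mathcal D$,

$$
\operatorname{Cov}(\mu)=\mathbb E\,[A^{-1}]\qquad\text{for a random matrix }A\in\mathcal K. \tag{7}
$$

Thus a linear inequality that holds for the covariance matrices of the Gaussian members of a Hessian class also holds for $\mu$.

#### Simple example

Let $\mu=N(0,1)$. The $M_k$ are then independent with law $N(0,2^{-k-1})$, and $\pi(H)=1$. For $f(x)=x^3$ we have $\pi(f')=3\sum_kM_k^2$, which has mean $3$ and variance $6$. The right side of (6) with $g=f$ is $9+6=15$, the sixth moment of $\mu$.

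### 3.1 Marginals and Minimum Principles

Let $V(\theta,x)$ be a $C^2$ function on $\Omega\times\mathbb R^p$, with $\Omega\subset\mathbb R^q$ open and nonempty. Define

$$
V_{\min}(\theta)=\min_xV(\theta,x),\qquad V_{\rm int}(\theta)=-\log\int e^{-V(\theta,x)}dx .
$$

In this subsection, $\mathcal K$ is any convex set of symmetric matrices of order $q+p$. We call $V$ *admissible* if the following conditions hold.

- The Hessian $\nabla^2V$ takes its values in $\mathcal K$.
- For each $\theta$, the function $V(\theta,\cdot)$ is convex and $e^{-V(\theta,\cdot)}$ is integrable.
- The Hessian grows at most polynomially in $x$, locally uniformly in $\theta$.

No convexity in $\theta$ is assumed. For $A_{xx}\succ0$, write $\operatorname{Sch}(A)=A_{\theta\theta}-A_{\theta x}A_{xx}^{-1}A_{x\theta}$.

**Theorem 2.** *For any closed convex set $\mathcal L$ of symmetric matrices of order $q$, the following are equivalent.*

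*(a) $\operatorname{Sch}(A)\in\mathcal L$ for every $A\in\mathcal K$ with $A_{xx}\succ0$.*

*(b) $\nabla^2V_{\min}\in\mathcal L$ on $\Omega$ for every admissible $V$ with $V_{xx}\succ0$.*

*(c) $\nabla^2V_{\rm int}\in\mathcal L$ on $\Omega$ for every admissible $V$.*

The proof is in Section SM2. When $\mathcal L$ is stable under adding positive semidefinite matrices, the bound (2) is enough to prove (c). For admissible potentials, that case covers the integral theorems of Prékopa, Berndtsson, and Ross and Witt Nyström. Theorem 2 removes the restriction on $\mathcal L$.

#### Simple example

A single half-space $\mathcal L$ shows how much the restriction excluded. Let $u,v$ be convex $C^2$ functions on $\mathbb R^p$ with Hessians of polynomial growth, and take

$$
V(\theta_1,\theta_2,x)=\tfrac12|x|^2+u(x+\theta_1)+v(x+\theta_2).
$$

The Hessian of $V$ is an affine function of $P=\nabla^2u\succeq0$ and $Q=\nabla^2v\succeq0$. The $(\theta_1,\theta_2)$ block of its Schur complement is $-P(I+P+Q)^{-1}Q$.

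Put $\tilde P=P(I+P)^{-1}$ and $\tilde Q=Q(I+Q)^{-1}$, which are positive semidefinite with norm less than one. Since $I+P+Q=(I+Q)(I-\tilde Q\tilde P)(I+P)$,

$$
\operatorname{tr}\left[P(I+P+Q)^{-1}Q\right]=\sum_{n\ge1}\operatorname{tr}\left[(\tilde P\tilde Q)^n\right]\ge0 .
$$

Theorem 2 therefore gives $\operatorname{tr}\operatorname{Cov}_\mu(\nabla u,\nabla v)\ge0$ for $\mu\propto e^{-u-v}\gamma$, where $\gamma$ is the standard Gaussian measure. For even $u$ and $v$, this reads

$$
\int(\nabla e^{-u})^\top\nabla e^{-v}\,d\gamma\ge0 .
$$

This is the differential form of the Gaussian correlation inequality, due to Pitt (1977) in the plane and to Royen (2014) in general.

### 3.2 Best Constants in Covariance Inequalities

We return to a convex set $\mathcal K$ of positive definite matrices. Let $E$ and $F$ be subspaces of $\mathbb R^p$ with arbitrary norms, and define

$$
\Gamma=\sup\left\{|v^\top A^{-1}w|:\ A\in\mathcal K,\ \|v\|_E\le1,\ \|w\|_F\le1\right\}.
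$$

**Theorem 3.** *Suppose $\Gamma<\infty$. Let $\mu\in\mathcal P(\mathcal K)$, and let $f,g\in\mathcal D$ have gradients in $E$ and $F$ respectively. For $1\le r,s\le\infty$ with $1/r+1/s=1$,*

$$
|\operatorname{Cov}_\mu(f,g)|\le\Gamma\,\big\|\|\nabla f\|_E\big\|_{L^r(\mu)}\,\big\|\|\nabla g\|_F\big\|_{L^s(\mu)} . \tag{8}
$$

*For every choice of $\mathcal K$, $E$, $F$ and $r$, the constant $\Gamma$ is the smallest possible.*

To see this, note that (6) bounds the left side by $\Gamma\,\mathbb E[\pi(\|\nabla f\|_E)\,\pi(\|\nabla g\|_F)]$. Since $\mathbb E\pi=\mu$, the map $h\mapsto\pi(h)$ is a contraction for every $L^r$ norm, and Hölder's inequality gives (8). Linear functions under $N(0,A^{-1})$ show that the constant cannot be lowered. $\square$

#### Simple example

Let $\mathcal K=\{A:\alpha I\preceq A\preceq\beta I\}$ with $0<\alpha<\beta$. The inverses of these matrices are exactly

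$$
\tfrac12(\alpha^{-1}+\beta^{-1})I+\tfrac12(\alpha^{-1}-\beta^{-1})T,\qquad T=T^\top,\quad\|T\|\le1. \tag{9}
$$

With Euclidean norms, $\Gamma=\alpha^{-1}$ when $E=F=\mathbb R^p$. It drops to $(\alpha^{-1}-\beta^{-1})/2$ when $E$ and $F$ are orthogonal and nonzero.

### 3.3 Response to Perturbation

Adding $v^\top x$ to a quadratic potential with Hessian $A$ shifts its minimizer by $-A^{-1}v$. The next result says that an entire log-concave measure can be moved using only averages of such shifts.

**Theorem 4.** *Suppose that all matrices in $\mathcal K$ are at least $\alpha I$, with $\alpha>0$. Let $B\subset\mathbb R^p$ be compact and convex, and let $D$ be the closed convex hull of $\{A^{-1}v:A\in\mathcal K,\ v\in B\}$. If $\mu_0,\mu_1\in\mathcal P(\mathcal K)$ have potentials with $\nabla(U_1-U_0)\in B$ everywhere, then there are $X_0\sim\mu_0$ and $X_1\sim\mu_1$ with*

$$
X_0-X_1\in D\quad\text{almost surely}.
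$$

*No smaller closed convex set has this property for all such pairs.*

The proof is in Section SM3. Khudiakova et al. (2025) bound the Euclidean length of $X_0-X_1$ under a lower bound on the Hessian. Theorem 4 locates the displacement itself, so it gives the optimal bound in every norm at once.

#### Simple example

Take the class in (9) and a linear tilt, $B=\{v\}$. Then $D$ is the Euclidean ball having the segment from $v/\beta$ to $v/\alpha$ as a diameter. In particular, the coupling satisfies $v^\top(X_0-X_1)\ge|v|^2/\beta$ almost surely.

## 4 Application to Lattice Fields

We now return to the model of Section 2.2. Its Hessian is the Laplacian with conductances $\nabla^2V_e(\nabla_e\phi)$. Because $L(C)$ is linear in $C$, we have

$$
\pi(H)=L(C),\qquad C_e=\int\nabla^2V_e(\nabla_e\phi)\,d\pi(\phi).
$$

Theorem 1 then gives the following.

**Corollary 5.** *For every gradient model (1), with spins of any dimension, there are random time-independent conductances $C_e$ such that*

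$$
\operatorname{Cov}(\phi)=\mathbb E\left[L(C)^{-1}\right].
$$

*Each $C_e$ lies in the convex hull of the range of $\nabla^2V_e$. Its mean equals the mean of $\nabla^2V_e(\nabla_e\phi)$ whenever the latter is finite.*

### 4.1 A Planar Sign Rule

In a planar electrical network, a current driven between two boundary vertices produces boundary voltage differences of a known sign (see Curtis et al., 1998). Since the network in Corollary 5 is static, this rule passes to the nonlinear model.

**Corollary 6.** *Let $m=1$. Suppose the graph is embedded in a closed disc, with distinct vertices $a,b,c,d$ in this cyclic order on its boundary. Then for all real $s,t$,*

$$
\mathbb P(\phi_a-\phi_b>s,\ \phi_d-\phi_c>t)\ \ge\ \mathbb P(\phi_a-\phi_b>s)\,\mathbb P(\phi_d-\phi_c>t).
$$

The potentials may differ from edge to edge and need not be even. In general the two events are not increasing in $\phi$, so the usual FKG inequality does not apply. The proof is in Section SM4.

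### 4.2 Exact Decay of Correlations

Next, consider an arbitrary Markov random field on a finite graph, with a block of coordinates at each vertex. Assume that $\alpha I\preceq H\preceq\beta I$ with $0<\alpha<\beta$. Assume also that the block $H_{ij}$ vanishes whenever $i$ and $j$ are distinct and not adjacent. No sign condition or weak coupling is required.

**Corollary 7.** *Let $f,g\in\mathcal D$ depend on sets of vertices at graph distance $n\ge1$, and let $1/r+1/s=1$. Then*

$$
|\operatorname{Cov}_\mu(f,g)|\le\frac{\beta-\alpha}{2\alpha\beta}\left(\frac{\sqrt\beta-\sqrt\alpha}{\sqrt\beta+\sqrt\alpha}\right)^{n-1}\|\nabla f\|_{L^r(\mu)}\|\nabla g\|_{L^s(\mu)}. \tag{10}
$$

*For every $n$, $\alpha$, $\beta$ and $r$, equality holds for some field on a path with $n+1$ vertices and some nonconstant $f,g$.*

Exponential decay itself can be obtained by the method of Helffer and Sjöstrand (1994), and the matrix estimate behind (10) is due to Demko et al. (1984). Corollary 7 identifies the exact worst case at every distance among all such log-concave fields. The proof is in Section SM4.

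## 5 Conclusion

We have replaced the BL inequality by an identity that holds under the same hypotheses. The identity inverts only averages of the Hessian, and these satisfy every convex constraint that the Hessian satisfies. Signs, optimal constants and marginalization rules can therefore be read off from the Gaussian case.

The method has limits. It transfers statements that survive averaging, so nonlinear facts about Gaussian covariances, such as the vanishing of a minor, are not covered. It represents covariances only and does not make $\mu$ a Gaussian mixture. Convexity in the integrated variables is used in the proof, so Theorem 2 does not contain the theorem of Karlin and Rinott (1980) for densities that are not log-concave.

Two directions seem promising. One is to decide whether a minimum principle implies its integral version without that convexity. The other is to study the spatial dependence of the conductances in Corollary 5, which could make elliptic homogenization directly available for gradient models.

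## Supplemental Materials

The supplement follows the references. It contains the proofs of Theorems 1, 2 and 4 and of Corollaries 6 and 7.

---

# Supplemental Materials

We use one standard fact about convex functions repeatedly. If $\Psi$ is finite and convex on $\mathbb R^p$ and $e^{-\Psi}$ is integrable, then $\Psi(x)\ge c|x|-c'$ for some $c>0$ and $c'$.

## SM1 Proof of the Averaged Hessian Formula

By this fact and induction, each $\Psi_k$ is convex and each $e^{-\Psi_k}$ is integrable, so the construction is well defined. For $k\ge1$, the function $\Psi_k$ is even. Let $\mathcal F_k=\sigma(M_0,\dots,M_{k-1})$, with $\mathcal F_0$ trivial.

**Step 1: Two martingales.** If $Y,Y'$ are independent with law $\nu_k$, the pair $\big((Y+Y')/2,(Y-Y')/2\big)$ has density proportional to $e^{-\Psi_k(m+y)-\Psi_k(m-y)}$. So $\nu_{k+1}$ is the conditional law of the half-difference given the midpoint. For every $\mathcal F_k$-measurable random function $\Phi\ge0$, this gives

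$$
\iint\Phi(y,y')\,d\nu_k(y)\,d\nu_k(y')=\mathbb E\left[\int\Phi(M_k+y,M_k-y)\,d\nu_{k+1}(y)\ \Big|\ \mathcal F_k\right]. \tag{S1}
$$

Define averaging and differencing operators by $\mathsf A_0h=h$, $\mathsf D_0f=f$ and

$$
\begin{aligned}
\mathsf A_{k+1}h(y)&=\tfrac12\left[\mathsf A_kh(M_k+y)+\mathsf A_kh(M_k-y)\right],\\
\mathsf D_{k+1}f(y)&=\tfrac12\left[\mathsf D_kf(M_k+y)-\mathsf D_kf(M_k-y)\right].
\end{aligned}
$$

By induction,

$$
\nabla\mathsf D_kf=\mathsf A_k\nabla f,\qquad\nabla^2\Psi_k=2^k\mathsf A_kH. \tag{S2}
$$

For $k\ge1$, the function $\mathsf D_kf$ is odd, and

$$
\mathsf A_kh(y)=2^{-k}\sum_{\varepsilon\in\{\pm1\}^k}h\left(M_0+\varepsilon_1M_1+\dots+\varepsilon_{k-1}M_{k-1}+\varepsilon_ky\right). \tag{S3}
$$

For $h\in L^1(\mu)$ and $f\in L^2(\mu)$, put

$$
N_k(h)=\nu_k(\mathsf A_kh),\qquad S_k(f)=2^k\operatorname{Var}_{\nu_k}(\mathsf D_kf).
$$

Both are martingales. For $N_k$, split $h$ into positive and negative parts and use (S1) with $\Phi=\frac12[\mathsf A_kh(y)+\mathsf A_kh(y')]$. For $S_k$, use $\Phi=\frac12[\mathsf D_kf(y)-\mathsf D_kf(y')]^2$ to get

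$$
\operatorname{Var}_{\nu_k}(\mathsf D_kf)=2\,\mathbb E\left[\nu_{k+1}\big((\mathsf D_{k+1}f)^2\big)\mid\mathcal F_k\right].
$$

By induction, the second moment on the right is finite almost surely. It is a variance, because $\mathsf D_{k+1}f$ is odd and $\nu_{k+1}$ is even.

**Step 2: The measure $\pi$.** The operators $\mathsf D_k$ fix the coordinate functions. Let $\sigma^2=\operatorname{tr}\operatorname{Cov}(\mu)$, which is finite. For $k\ge1$, Step 1 gives

$$
\mathbb E\,\nu_k(|y|^2)=2^{-k}\sigma^2,\qquad\mathbb E|M_k|^2=2^{-k-1}\sigma^2.
$$

Hence $R=\sum_{k\ge0}|M_k|$ has finite mean, and $\pi$ is supported in the closed ball of radius $R$.

The point in (S3) is within distance $|y|+\sum_{j\ge k}|M_j|$ of the point (5) with the same first $k$ signs. This has two consequences. First, on the event $R<\infty$, uniform continuity on compact sets shows that for every continuous $h$,

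$$
\mathsf A_kh(2^{-k/2}z)\longrightarrow\pi(h)\quad\text{uniformly for $z$ in bounded sets}. \tag{S4}
$$

Second, for bounded Lipschitz $h$,

$$
\mathbb E|N_k(h)-\pi(h)|\le\operatorname{Lip}(h)\Big(\mathbb E\,\nu_k(|y|)+\sum_{j\ge k}\mathbb E|M_j|\Big)\longrightarrow0 .
$$

Since $N_k(h)$ is a martingale, it follows that

$$
N_k(h)=\mathbb E[\pi(h)\mid\mathcal F_k]. \tag{S5}
$$

For each $G\in\mathcal F_k$, the maps $h\mapsto\mathbb E[\mathbf 1_GN_k(h)]$ and $h\mapsto\mathbb E[\mathbf 1_G\pi(h)]$ are finite measures that agree on bounded Lipschitz functions. So (S5) holds for all Borel $h\ge0$. The case $k=0$ is $\mathbb E\pi=\mu$.

**Step 3: Uniform integrability.** Let $f\in\mathcal D$. Apply (2) to the measure $\nu_k$ and the function $\mathsf D_kf$. By (S2), the joint convexity of $v^\top A^{-1}v$, and (S5),

$$
S_k(f)\le\nu_k\left((\mathsf A_k\nabla f)^\top(\mathsf A_kH)^{-1}\mathsf A_k\nabla f\right)\le N_k(e_f)=\mathbb E[\pi(e_f)\mid\mathcal F_k].
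$$

The right side is uniformly integrable and converges almost surely to $\pi(e_f)$. Therefore the martingale $S_k(f)$ converges almost surely and in $L^1$. Its limit satisfies

$$
\mathbb E\,S_\infty(f)=\operatorname{Var}_\mu(f),\qquad0\le S_\infty(f)\le\pi(e_f). \tag{S6}
$$

**Step 4: The limit for compactly supported $f$.** Let $f\in C^1_c$, and fix an outcome with $R<\infty$. For $k\ge1$, define

$$
\tilde\Psi_k(z)=\Psi_k(2^{-k/2}z)-\Psi_k(0),\qquad\tilde f_k(z)=2^{k/2}\,\mathsf D_kf(2^{-k/2}z).
$$

Then $S_k(f)=\int\tilde f_k^2e^{-\tilde\Psi_k}dz\big/\int e^{-\tilde\Psi_k}dz$.

By parity, $\tilde\Psi_k$, $\nabla\tilde\Psi_k$ and $\tilde f_k$ vanish at the origin. By (S2) and (S4), $\nabla^2\tilde\Psi_k\to\pi(H)$ and $\nabla\tilde f_k\to\pi(\nabla f)$ locally uniformly. Thus

$$
\tilde\Psi_k(z)\to\tfrac12z^\top\pi(H)z,\qquad\tilde f_k(z)\to\pi(\nabla f)^\top z,
$$

also locally uniformly.

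The matrix $\pi(H)$ is positive definite. So for some $c>0$ and all large $k$, we have $\tilde\Psi_k\ge c$ on the unit sphere. Convexity then gives $\tilde\Psi_k(z)\ge c|z|$ for $|z|\ge1$. In addition, $\tilde\Psi_k\ge0$ and $|\tilde f_k(z)|\le\|\nabla f\|_\infty|z|$ everywhere. Dominated convergence reduces the limit of $S_k(f)$ to a Gaussian integral:

$$
S_\infty(f)=\pi(\nabla f)^\top\pi(H)^{-1}\pi(\nabla f). \tag{S7}
$$

**Step 5: General $f$.** Let $f\in\mathcal D$, and let $\chi_n\in C_c^\infty$ equal one on the ball of radius $n$. Both $\chi_nf$ and $(1-\chi_n)f$ belong to $\mathcal D$.

On the event $R<n$, the gradient of $(1-\chi_n)f$ vanishes on the support of $\pi$. By (S6), $S_\infty((1-\chi_n)f)=0$ almost surely on this event. Since $S_k^{1/2}$ is a seminorm, we have $S_\infty(f)=S_\infty(\chi_nf)$ there, and also $\pi(\nabla f)=\pi(\nabla(\chi_nf))$.

Letting $n\to\infty$ proves (S7) almost surely for $f$. Together with (S6), this gives (6) for $g=f$. Polarization gives the general case. $\square$

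## SM2 Proof of the Marginalization Criterion

If $A\in\mathcal K$ and $A_{xx}\succ0$, the quadratic form with Hessian $A$ is admissible. For this form, both $V_{\min}$ and $V_{\rm int}$ have Hessian $\operatorname{Sch}(A)$. So each of (b) and (c) implies (a).

If $V$ is admissible and $V_{xx}\succ0$, then $V(\theta,\cdot)$ has a unique minimizer $x(\theta)$. The implicit function theorem gives $\nabla^2V_{\min}(\theta)=\operatorname{Sch}(\nabla^2V(\theta,x(\theta)))$. So (a) implies (b).

It remains to show that (a) implies (c). Fix $\theta$, and let $\mu\propto e^{-V(\theta,\cdot)}$. Choose a sphere about the origin on which $V(\theta,x)>V(\theta,0)+1$. This strict inequality persists for $\theta'$ near $\theta$, so convexity gives $V(\theta',x)\ge c|x|-c'$ uniformly for such $\theta'$. The first two derivatives of $V$ grow at most polynomially in $x$. We may therefore differentiate twice under the integral and obtain

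$$
\nabla^2V_{\rm int}(\theta)=\mu(V_{\theta\theta})-\operatorname{Cov}_\mu(\nabla_\theta V). \tag{S8}
$$

Suppose first that $V_{xx}\succeq\delta I$ for some $\delta>0$. The coordinates of $\nabla_\theta V(\theta,\cdot)$ then lie in $\mathcal D$. Theorem 1 turns (S8) into

$$
\nabla^2V_{\rm int}(\theta)=\mathbb E\left[\pi(V_{\theta\theta})-\pi(V_{\theta x})\pi(V_{xx})^{-1}\pi(V_{x\theta})\right]=\mathbb E\left[\operatorname{Sch}\big(\pi(\nabla^2V)\big)\right].
$$

Since $\pi(\nabla^2V)\in\mathcal K$, the matrix inside the expectation lies in $\mathcal L$, and so does its mean.

In general, let $A^0=\mu(\nabla^2V)$. The mean of an integrable random vector in a finite-dimensional convex set belongs to that set, so $A^0\in\mathcal K$. Also $A^0_{xx}\succ0$. Otherwise $V(\theta,\cdot)$ would be affine along every line in some direction, contradicting integrability.

With $z=(\theta,x)$ and $0<\eta<1/2$, the function $(1-\eta)V+\frac\eta2z^\top A^0z$ is admissible and falls under the first case. As $\eta\to0$, the right side of (S8) for this function converges to that for $V$, by dominated convergence. Since $\mathcal L$ is closed, (c) follows. $\square$

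## SM3 Proof of the Coupling Theorem

The set $D$ is compact, because $\|A^{-1}\|\le1/\alpha$. Let $\sigma_D(w)=\max_{d\in D}w^\top d$ be its support function. Put $h=U_1-U_0$ and $\mu_t\propto e^{-U_0-th}$ for $0\le t\le1$. Each $\mu_t$ belongs to $\mathcal P(\mathcal K)$.

Apply Theorem 1 to $\mu_t$. The vector $\pi(H)^{-1}\pi(\nabla h)$ lies in $D$. So for every Lipschitz $f\in C^1$,

$$
\operatorname{Cov}_{\mu_t}(f,h)\le\mathbb E\,\sigma_D(\pi(\nabla f))\le\mu_t(\sigma_D(\nabla f)). \tag{S9}
$$

Let $\varphi$ be bounded and Lipschitz, and set $\varphi_t(x)=\max_{d\in D}\varphi(x+td)$. Since $D$ is convex, $\varphi_{t+s}(x)\ge\varphi_t(x+sd)$ for all $d\in D$ and $s\ge0$.

Let $f_t$ be the convolution of $\varphi_t$ with a smooth, compactly supported probability density. It satisfies the same inequality and is Lipschitz in $t$. Its first two derivatives in $x$ are bounded uniformly in $t$. Taylor expansion, followed by maximization over $d$, gives

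$$
f_{t+s}\ge f_t+s\,\sigma_D(\nabla f_t)-O(s^2)
$$

uniformly in $x$.

For fixed bounded $f$, we have $\frac d{dt}\mu_t(f)=-\operatorname{Cov}_{\mu_t}(f,h)$. Hence $t\mapsto\mu_t(f_t)$ is Lipschitz, and by (S9) its lower right derivative is at least

$$
\mu_t(\sigma_D(\nabla f_t))-\operatorname{Cov}_{\mu_t}(f_t,h)\ge0 .
$$

So $\mu_0(f_0)\le\mu_1(f_1)$. Shrinking the mollifier gives $\mu_0(\varphi)\le\mu_1(\varphi_1)$.

For a nonempty closed set $G$, take $\varphi=(1-n\operatorname{dist}(\cdot,G))_+$, so that $\varphi_1=(1-n\operatorname{dist}(\cdot,G-D))_+$. Letting $n\to\infty$ gives $\mu_0(G)\le\mu_1(G-D)$. By Strassen (1965, Theorem 11), this inequality for all closed $G$ implies that there is a coupling supported on the closed set $\{(x_0,x_1):x_0-x_1\in D\}$.

For optimality, take $\mu_0=N(0,A^{-1})$ and $\mu_1=N(-A^{-1}v,A^{-1})$ with $A\in\mathcal K$ and $v\in B$. Under any coupling, $X_0-X_1$ has mean $A^{-1}v$. Every closed convex set that contains $X_0-X_1$ almost surely must contain this point. $\square$

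## SM4 Proofs for Lattice Fields

**Proof of Corollary 6.** Let $F,G$ be nondecreasing $C^1$ functions on $\mathbb R$ with bounded derivatives. Let $u$ be the voltage in the random network $C$ when a unit current enters at $a$ and leaves at $b$. Since $\pi(H)=L(C)$, formula (6) reads

$$
\operatorname{Cov}\big(F(\phi_a-\phi_b),G(\phi_d-\phi_c)\big)=\mathbb E\left[\pi\big(F'(\phi_a-\phi_b)\big)\,\pi\big(G'(\phi_d-\phi_c)\big)\,(u_d-u_c)\right].
$$

We claim that $u_d\ge u_c$. Consider the connected component of $\{i:u_i\ge u_c\}$ that contains $c$. Every edge leaving it carries a strictly positive outward current. The component must therefore contain the source $a$; this is also true if no edge leaves it, since the graph is connected. Likewise, the component of $\{i:u_i\le u_d\}$ that contains $d$ must contain $b$.

If $u_d<u_c$, these components give vertex-disjoint paths from $a$ to $c$ and from $b$ to $d$. That is impossible for four boundary points of a disc in the given cyclic order. So the covariance is nonnegative. Letting $F$ and $G$ increase to the indicators of $(s,\infty)$ and $(t,\infty)$ completes the proof. $\square$

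**Proof of Corollary 7.** Let $\Delta_n$ denote the constant in (10). We use a classical theorem of Chebyshev, quoted by Demko et al. (1984). The best uniform approximation $P_*$ to $1/t$ on $[\alpha,\beta]$ by a polynomial of degree at most $n-1$ has error exactly $\Delta_n$. The difference $1/t-P_*(t)$ takes the values $\pm\Delta_n$, with alternating signs, at points $t_0<\dots<t_n$ of the interval.

Let $\mathcal K$ be the convex set of symmetric matrices with the given sparsity and with spectrum in $[\alpha,\beta]$. If $v$ and $w$ are supported on vertex sets at distance $n$, then $v^\top P_*(A)w=0$ for $A\in\mathcal K$. Hence

$$
|v^\top A^{-1}w|=|v^\top(A^{-1}-P_*(A))w|\le\Delta_n|v||w| ,
$$

and Theorem 3 gives (10).

For equality, put probability weights $w_j\propto\prod_{i\ne j}|t_j-t_i|^{-1}$ on the points $t_j$. An $n$th divided difference annihilates polynomials of lower degree, so $\sum_j(-1)^jw_jP(t_j)=0$ whenever $\deg P<n$. The orthonormal polynomials $P_0=1,P_1,\dots,P_n$ of these weights therefore satisfy $P_n(t_j)=\pm(-1)^j$, with one choice of sign for all $j$.

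In this basis, multiplication by $t$ is a symmetric tridiagonal matrix $A$ with eigenvalues $t_0,\dots,t_n$, and

$$
|(A^{-1})_{0n}|=\Big|\sum_j(-1)^jw_j\big(t_j^{-1}-P_*(t_j)\big)\Big|=\Delta_n .
$$

The field $N(0,A^{-1})$, with $f=x_0$ and $g=x_n$, attains equality in (10). $\square$
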